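\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curlR}{\mathcal{R}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{defi}{Definition}[section]
\newtheorem{rema}[defi]{Remark}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Ancient Ricci flows coming out of convex sets]
{Ancient Ricci flows coming out of convex sets, and eternal solutions which are not solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n+1\geq 3$ we construct ancient solutions to Ricci flow with non-negative curvature operator which, after scaling down, converge as $t\to-\infty$ to any prescribed convex set in $\R^n$ circumscribed about a ball. Among them are eternal solutions with uniformly bounded, positive curvature operator which are not steady solitons. Hence Hamilton's theorem on eternal solutions fails, already in dimension three, without the assumption that the scalar curvature attains its maximum. Following a fixed point forward in time, we also obtain steady gradient solitons with prescribed asymptotic cones.
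\end{abstract}

\maketitle

\section{Introduction and statement of results}

\noindent Let $(M,g(t))_{t\in I}$ be a smooth family of complete Riemannian manifolds solving $\partial_t g=-2\Ric$. It is called \emph{ancient} if $I$ is unbounded below and \emph{eternal} if $I=\R$. A \emph{steady gradient soliton} is a complete metric with $\Ric=\nabla^2f$ for some function $f$. It generates an eternal solution, all of whose time slices are isometric.

Hamilton \cite{HaEt} proved a converse. An eternal solution with uniformly bounded, positive curvature operator is a steady gradient soliton, \emph{provided its scalar curvature attains its maximum on $M\times\R$}. Can this proviso be removed? It can in dimension two \cite{DS,Chu}, and for non-collapsed solutions in dimension three \cite{Br}. To our knowledge the general question has been open in all dimensions greater than two. We show that the answer is no in each of them.

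Our method comes from the paper \cite{SS} of Schulze and Simon on expanding solitons. There, a solution coming out of a singular space is obtained as a limit of smooth flows with non-negative curvature operator, using the scale invariant curvature estimates which lower volume bounds provide. The Harnack inequality, applied at one fixed point, then shows that the limit is a soliton. We carry out this scheme for solutions which collapse along a circle. The singular space now appears at time $-\infty$, and distances have to be divided by $|t|$ instead of $\sqrt{|t|}$.

\begin{defi}
For a closed, non-empty set $\Omega\subset S^{n-1}$ let
\begin{align*}
P_\Omega&:=\{y\in\R^n : \la y,\omega\ra\leq 1 \text{ for all }\omega\in\Omega\},\\
K_\Omega&:=\{y\in\R^n : \la y,\omega\ra\leq 0 \text{ for all }\omega\in\Omega\}.
\end{align*}
An ancient solution {\bf comes out of} $P_\Omega$ if, for some fixed $o\in M$, the spaces $(M,(2t)^{-2}g(t),o)$ converge to $(P_\Omega,0)$ in the pointed Gromov-Hausdorff sense as $t\to-\infty$.
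\end{defi}

\begin{theo}\label{main}
Let $n\geq2$ and let $\Omega\subset S^{n-1}$ be closed and non-empty. There is a complete, $O(2)$-invariant ancient solution $(M^{n+1},g(t))$ with non-negative curvature operator which comes out of $P_\Omega$ and has the following properties.
\begin{itemize}
\item[(i)] If $\Omega$ spans $\R^n$, then the curvature operator is positive. In this case $M$ is diffeomorphic to $S^{n+1}$ if $P_\Omega$ is bounded, and to $\R^{n+1}$ otherwise.
\item[(ii)] If $\Omega$ lies in an open hemisphere, then the solution is eternal and its curvature is bounded on $M\times\R$.
\item[(iii)] If $\Omega$ lies in an open hemisphere but in no affine hyperplane, then no two time slices are isometric.
\end{itemize}
\end{theo}

\noindent Taking $n+1$ affinely independent points in an open hemisphere, we obtain:

\begin{coro}
For every $m\geq3$ there is a complete eternal solution to Ricci flow on $\R^m$ with uniformly bounded, positive curvature operator which is not a steady soliton.
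\end{coro}

\begin{rema}
The set $\Omega$ consists of the outer normals of $P_\Omega$ at the boundary points with a unique supporting hyperplane. Non-congruent sets $\Omega$ therefore give solutions which are distinct modulo isometry, scaling and time translation. In particular, for every $k\geq3$, every $k$-gon with an inscribed circle gives an ancient solution on $S^3$.
\end{rema}

\noindent The construction also produces solitons.

\begin{theo}\label{soliton}
Let $n\geq 2$ and let $\Omega\subset S^{n-1}$ be closed. Assume there is a unit vector $\omega_*$ in the interior of the convex cone spanned by $\Omega$ such that $\la\cdot,\omega_*\ra$ is constant on $\Omega$. Then there is a steady gradient soliton on $\R^{n+1}$ with positive curvature operator whose asymptotic cone is $K_\Omega$.
\end{theo}

\noindent Finally, the curvature need not be bounded if $\Omega$ is not as in (ii).

\begin{theo}\label{unbounded}
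For every $m\geq4$ there is a complete ancient solution on $\R^m$ with positive curvature operator whose curvature is unbounded on every time slice.
\end{theo}

\noindent We do not address the uniqueness of these solutions.

\section{Previous results and structure of the paper}

\noindent The non-collapsed ancient solutions with bounded curvature in dimension three were classified by Brendle \cite{Br} and by Brendle, Daskalopoulos and \v{S}e\v{s}um \cite{BDS}. For recent work on the non-collapsed case in higher dimensions, see \cite{BL,Deng,Fang}. Our solutions are collapsed at large scales.

Collapsed ancient solutions on $S^3$ were found by Fateev \cite{Fa}; see also Bakas, Kong and Ni \cite{BKN}. Closest to our setting is the work of Bourni, Buttsworth, Lafuente and Langford \cite{BBLL}, who construct an $O(2)\times O(n)$-invariant ancient solution on $S^{n+1}$ whose circle orbits have bounded length. It corresponds to $\Omega=S^{n-1}$. In all these examples the symmetry reduces the flow to at most one space variable. We impose no symmetry on $P_\Omega$.

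Lai \cite{Lai1,Lai2} constructed three-dimensional steady solitons asymptotic to sectors of every angle in $(0,\pi)$. This is the case $n=2$ of Theorem \ref{soliton}. In higher dimensions, Lai \cite{Lai1} and Chan, Lai and Lee \cite{CLL} obtained families indexed by finitely many parameters, namely the eigenvalues of the Ricci tensor at the tip. For $n\geq3$ the cones in Theorem \ref{soliton} form an infinite-dimensional family, which contains polyhedral cones with arbitrarily many faces.

Theorem \ref{main} is modelled on results of Bourni, Langford and Tinaglia \cite{BLT} for mean curvature flow. They construct convex ancient solutions out of circumscribed polytopes, including eternal ones which do not translate. In that setting the ambient space supplies coordinates and an avoidance principle. We replace these by solutions of the heat equation and by the inequalities of Theorem \ref{preserved}. The first of these inequalities is analogous to Modica's gradient estimate \cite{Mo}. The third is analogous to the bound $H\geq|\la\nu,e\ra|$ for convex ancient mean curvature flows in a slab. Sums of exponentials are familiar barriers for reaction-diffusion fronts, see \cite{HN}. The upper bound in Lemma \ref{barriers} is an equivariant form of Hamilton's estimate for the area of a minimal disc \cite{HaNS}.\\[1ex]
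{\bf Structure of the paper:} Section 3 contains notation. In Section 4 we find the preserved inequalities, and initial metrics which satisfy them. In Section 5 we locate the axis of rotation, with errors independent of the starting time, and let the starting time go to $-\infty$. In Section 6 we scale down the limit and prove the theorems. Appendix A shows that the curvature operator is positive. Appendix B records a local curvature estimate.

\section{Notation}

\begin{itemize}
\item $d_t$ is the distance of $g(t)$, $B_t(p,r)$ is a closed ball for $d_t$, and $B(y,r)$ is a closed Euclidean ball.
\item $\curlR$ is the curvature operator and $R$ the scalar curvature. Sectional curvatures are $R_{ijij}$.
\item $\Box=\partial_t-\Delta_{g(t)}$, and $\Delta_Lh_{ij}=\Delta h_{ij}+2R_{ikjl}h_{kl}-R_{ik}h_{kj}-R_{jk}h_{ik}$.
\item A complete metric on $M^{n+1}$ is \emph{rotational} if it is $O(2)$-invariant and of the form $g=\bar g+\ph^2d\theta^2$, $\theta\in\R/2\pi\mathbb Z$. Here $(N^n,\bar g)$ is the orbit space. Its boundary $\Gamma\neq\emptyset$, the \emph{axis}, is totally geodesic and is the zero set of $\ph$. We identify $N$ with $\{\theta=0\}\subset M$.
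\item $q=|\nabla\ph|$, $\nu=\nabla\ph/q$ and $e_\theta=\ph^{-1}\partial_\theta$. On $\Gamma$ we have $q=1$.
\item $A=-\ph^{-1}\nabla^2\ph|_{TN}$ and $\rho=\tr A=\Ric(e_\theta,e_\theta)$.
\item If $\ph<1$, then $v=1-\ph^2$ and $W=-\frac12\log v$.
\end{itemize}

\noindent For $Y\in TN$ we have $\curlR(Y\wedge e_\theta)=AY\wedge e_\theta$ and $\Ric(Y,e_\theta)=0$. Suppose $\curlR\geq0$. Then $\Ric|_{TN}\geq A\geq0$, so $\ph$ is concave on $N$. The distance to $\Gamma$ is also concave on $N$, by \cite[Theorem 1.10]{CG}. Along a gradient line of $\ph$ we have $d(q^2)/d(\ph^2)=-A(\nu,\nu)$. So $q$ does not decrease as we descend, the line reaches $\Gamma$, and
\begin{equation}\label{qbound}
1-\ph^2\sup|A|\leq q^2\leq1\qquad\text{wherever }q\neq0.
\end{equation}

\section{Short time estimates}

\noindent In this section all solutions are complete and have bounded curvature on compact time intervals. Such solutions exist by \cite{Shi}, and they preserve isometries \cite{CZ} and the condition $\curlR\geq0$. The maximum principle applies to bounded functions and tensors. We need the following case.
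\begin{itemize}
\item[$(*)$] If $\curlR\geq0$, then a bounded Hermitian two-tensor which solves $\partial_th=\Delta_Lh$ and is initially non-negative remains non-negative.
\end{itemize}
This is Hamilton's tensor maximum principle. Indeed, a non-negative $h$ is a sum of tensors $w\otimes\bar w$, and $R_{ikjl}\zeta_iw_k\bar\zeta_j\bar w_l\geq0$ for all complex vectors $\zeta,w$.

\begin{theo}\label{preserved}
Let $g(t)$ be a rotational solution with $\curlR\geq0$ and $\ph<1$. If the three inequalities
\begin{equation}\label{three}
q\leq v,\qquad \rho\,\Ric|_{TN}\geq4\,d\ph\otimes d\ph,\qquad \rho\geq2q
\end{equation}
hold initially, then they hold at all later times.
\end{theo}

\noindent All three are equalities on the cigar $ds^2+\tanh^2\!s\,d\theta^2$.

\begin{proof}
The Killing field $X=\partial_\theta$ satisfies $\Delta X=-\Ric(X)$ and $|\nabla X|^2=2q^2$. Since $v=1-|X|^2$, this gives
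\begin{equation}\label{boxv}
\Box v=4q^2.
\end{equation}
Moreover $\partial_tX^\flat=-2\Ric(X,\cdot)$, so $X^\flat$ solves the Hodge heat equation. Hence the two-form $\sigma=\frac12dX^\flat=d\ph\wedge\ph\,d\theta$ solves $\partial_t\sigma=\Delta_L\sigma$. The Ricci tensor solves the same equation. The second inequality in \eqref{three} says exactly that the Hermitian tensor $\Ric+2i\sigma$ is non-negative, so it is preserved by $(*)$.

As $|\sigma|^2=2q^2$, Kato's inequality yields
\begin{equation}\label{boxq}
\Box q\leq2qA(\nu,\nu)\qquad\text{where }q>0 .
\end{equation}
Put $u=\log\ph$. We have $\la\nabla u,\nabla(q-v)\ra=-qA(\nu,\nu)+2q^2$, and therefore
\[
\Box(q-v)\leq-2\la\nabla u,\nabla(q-v)\ra .
\]
On $\{q-v>\ep\}$ we have $q>0$, and $\ph^2>\ep$ by \eqref{qbound}. So $\nabla u$ is bounded there, and the maximum principle shows that this set is empty for each $\ep>0$.

Off the axis, $\partial_tu=\Delta u=-\rho$ and $\nabla^2u=-A-du\otimes du+|\nabla u|^2e_\theta\otimes e_\theta$. Differentiating $\Box u=0$ in time gives $\Box\rho=-2\la\Ric,\nabla^2u\ra$, that is,
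\[
\Box\rho=2\la\Ric,A\ra+2|\nabla u|^2\big(\Ric(\nu,\nu)-\rho\big).
\]
On the axis $\Ric(\nu,\nu)=\rho$ by symmetry, so $\rho\geq2q$ there by the second inequality. At a point where $\rho<2q$, the second inequality gives $\rho>0$, $\Ric(\nu,\nu)\geq4q^2/\rho\geq\rho$ and
\[
2\la\Ric,A\ra\geq\frac{8q^2}{\rho}A(\nu,\nu)\geq4qA(\nu,\nu).
\]
By \eqref{boxq}, $\Box(2q-\rho)\leq0$ wherever $2q-\rho>0$. The third inequality follows.
\end{proof}

\noindent We now construct initial metrics. Choose a sequence $(\omega_i)_{i\geq1}$ which is dense in $\Omega$, allowing repetitions, and put
\[
\ell_i(y,t)=\la y,\omega_i\ra+2t-4i .
\]
We distinguish two cases.
\begin{itemize}
\item[(H)] There are a unit vector $\omega_*$ and $c>0$ with $\la\omega,\omega_*\ra\geq c$ on $\Omega$.
\item[(G)] There are no such $\omega_*$ and $c$.
\end{itemize}
Let $T$ be large. In case (G) we add the $2n$ functions $\pm y_k+2t-T$ to the list of the $\ell_i$, until we let $T\to\infty$ in Theorem \ref{limit}. Define
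\[
D=-2\log\sum_ie^{\ell_i/2},\qquad D^+=\inf_i(-\ell_i),\qquad b(y)=\frac12\log\sum_ie^{2\ell_i(y,-T)} .
\]
The functions $D\leq D^+$ are concave and $1$-Lipschitz in $y$, and they decrease at rate $2$ in $t$. Since $\sum e^{\ell_i(0,0)/2}\leq1$, we have
\begin{equation}\label{Db}
D(y,t)\geq-2t-|y|,\qquad -D^+(\cdot,-T)\leq b\leq-D(\cdot,-T).
\end{equation}
The gradient $b'$ is a weighted mean of unit vectors, and the Hessian $b''$ is twice their covariance. Hence
\[
\beta:=|b'|^2\leq1,\qquad b''\geq0,\qquad\tr b''=2(1-\beta).
\]
Write the metric of the open unit hemisphere $S^2_+$ as $dz^2+\sin^2\!z\,d\theta^2$, and let
\[
M_T=\{(y,z,\theta)\in\R^n\times S^2_+ : b(y)-\log\cos z=0\}.
\]
Put $\tau=\tan^2z$ and $\lambda=\sqrt{\beta+\tau}\leq\sec z$. Since $b$ is convex and $b(0)<0$, we have $\lambda>0$ on $M_T$. So $M_T$ is a smooth hypersurface, closed as a subset of $\R^n\times S^2$. It is rotational, with $\ph=\sin z$ and $W=-b$. The coordinate $y$ maps its orbit space homeomorphically onto $\{b\leq0\}$, and we denote the inverse map by $\iota$. The unit normal is $\lambda^{-1}(b'+\tan z\,\partial_z)$, and the second fundamental form is
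\[
\II=\lambda^{-1}\big(b''+\sec^2\!z\,dz^2+e_\theta\otimes e_\theta\big)\big|_{TM_T}\geq0 .
\]
In case (G), $M_T$ is diffeomorphic to $S^{n+1}$. In case (H), $\lambda\geq\la b',\omega_*\ra\geq c$.

\begin{lemm}\label{initial}
The induced metric on $M_T$ has $\curlR\geq0$ and satisfies \eqref{three}. Furthermore,
\begin{equation}\label{ricII}
\lambda^{-1}\II\leq\Ric\leq5\lambda^{-1}\II,\qquad R\leq20\lambda^{-2}\leq 20\cot^2 z.
\end{equation}
\end{lemm}

\begin{proof}
The Gauss equation gives $\curlR\geq0$ and $A=dz^2+\lambda^{-1}\II|_{TN}\geq2\,dz^2$. We have $|\nabla z|^2=\beta/(\beta+\tau)\leq\cos^2z$, so $q\leq\cos^2z=v$.

The $\R^n$-component of the normal has squared length $\beta/\lambda^2$. Hence $\tr_{TN}b''\geq2(1-\beta)\tau/\lambda^2$, and
\[
\rho\geq\frac{\beta}{\lambda^2}+\frac{(1+\tau)\beta+2(1-\beta)\tau}{\lambda^4}=\frac{\beta^2+\beta+2\tau}{(\beta+\tau)^2}.
\]
The right-hand side is at least $\lambda^{-2}$. It is also at least $2/(1+\tau)=2v$, because
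\[
(\beta^2+\beta+2\tau)(1+\tau)-2(\beta+\tau)^2=(1-\beta)\big(\beta+\tau(2-\beta)\big)\geq0 .
\]
Thus $\rho\geq2q$ and $\rho A\geq4\cos^2\!z\,dz^2=4\,d\ph\otimes d\ph$, which proves \eqref{three}.

The lower bound in \eqref{ricII} follows from $A\geq\lambda^{-1}\II|_{TN}$ and $\rho\geq\lambda^{-2}$. For the upper bounds, the Gauss equation gives
\[
\Ric\leq dz^2+|\nabla z|^2e_\theta\otimes e_\theta+(\tr\II)\,\II .
\]
The first two terms together are at most $\lambda^{-1}\II$, and $\tr\II\leq4\lambda^{-1}$.
\end{proof}

\noindent In both cases $M_T$ has bounded curvature. Let $g(t)$, $t\geq-T$, be the maximal solution starting from it at time $-T$. Since $\ph$ does not increase in time, Theorem \ref{preserved} applies.

The coordinate map $y:M_T\to\R^n$ has bounded gradient and Hessian. Let $x$ be the solution of $\Box x=0$ with $x(\cdot,-T)=y$ for which $x-y$, $\nabla x$ and $\nabla^2x$ are bounded on compact time intervals. It is $O(2)$-invariant.

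\begin{lemm}\label{caloric}
The map $x(\cdot,t)$ is $1$-Lipschitz, and $|\partial_tx|\leq R$. In case (H) the solution exists for all $t\geq-T$ and satisfies $R\leq45c^{-2}$.
\end{lemm}

\begin{proof}
For a unit vector $\omega$ put $x^\omega=\la x,\omega\ra$. Then $\Box|\nabla x^\omega|^2=-2|\nabla^2x^\omega|^2$, so $|\nabla x^\omega|\leq1$. The Hessian of $x^\omega$ solves $\partial_th=\Delta_Lh$, and initially it equals $-\la b',\omega\ra\lambda^{-1}\II$. By \eqref{ricII} and $(*)$ we get $\pm\nabla^2x^\omega\leq\Ric$. Taking the trace gives $|\partial_tx^\omega|\leq R$.

In case (H) put $f=-5c^{-1}x^{\omega_*}$. The same reasoning gives $0\leq\Ric\leq\nabla^2f$. Hence
\[
\Box\big(R+|\nabla f|^2\big)=2|\Ric|^2-2|\nabla^2f|^2\leq0 .
\]
So $R\leq20c^{-2}+25c^{-2}$, and the solution cannot become singular.
\end{proof}

\section{Long time existence and estimates}

\noindent The next lemma bounds the speed of the axis from both sides. Its constants do not depend on $T$, which is what allows every face of $P_\Omega$ to survive in the limit.

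\begin{lemm}\label{barriers}
For all $p\in M_T$,
\begin{equation}\label{inner}
d_t(p,\Gamma)\geq W(p,t)\geq D(x(p,t),t)-2 .
\end{equation}
If $\ph(\iota y,t)\geq3/4$, then
\begin{equation}\label{outer}
d_t(\iota y,\Gamma)\leq6D^+(y,t)+18 .
\end{equation}
\end{lemm}

\begin{proof}
We have $|\nabla W|=\ph q/v\leq1$, and $W=0$ on $\Gamma$. This gives the first inequality in \eqref{inner}. Put $s=v^{1/4}\in(0,1]$ and $h=s-s^2/2$. From \eqref{boxv} and $|\nabla v|^2=4(1-v)q^2$ we compute
\[
\Box h=\frac{q^2}{v^2}\Big(\frac34h-\frac{s^2}8+\frac{s^5}4-\frac{s^6}2\Big)\leq\frac34h .
\]
Here we used $q\leq v$ and $s/4-s^2/2\leq1/32$. On the other hand, $U=\sum_ie^{\ell_i(x,t)/2}$ satisfies $\Box U\geq\frac34U$, since $x$ is $1$-Lipschitz. Initially $h\leq e^{b/2}\leq U$ by \eqref{Db}. As $h-U$ is bounded above, the maximum principle gives $\frac12e^{-W/2}\leq h\leq U$. This proves \eqref{inner}.

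Now let $p=\iota y$ and $\ph(p,t)\geq3/4$. For small $\ep>0$ and each time in $[-T,t]$, let $a_\ep$ be the infimum of $\int\ph\,ds$ over curves in $N$ from $\{\ph\leq\ep\}$ to $p$. This is a non-increasing function of time. At a given time the infimum is attained by a unit speed curve $\gamma$. This curve leaves $\{\ph=\ep\}$ orthogonally and satisfies $\ph\nabla_{\gamma'}\gamma'=(\nabla\ph)^\perp$, so that
\[
(\ph\circ\gamma)''\geq-\ph A(\gamma',\gamma').
\]
It remains admissible at later times. Therefore, at almost every time,
\begin{align*}
\frac{d}{dt}a_\ep&\leq-\int_\gamma\big(\rho+\Ric(\gamma',\gamma')\big)\ph\,ds
\leq-2\int_\gamma\ph A(\gamma',\gamma')\,ds\\
&\leq2q(p)-2q(\gamma(0))\leq\rho(p)-2+C_{T,t}\,\ep^2 .
\end{align*}
The last step uses \eqref{three} and \eqref{qbound}. Note that $\rho(p)=-\partial_t\log\ph(p)$.

At time $-T$, the ray from $y$ in the direction of $\nabla\ell_i$ meets $\{b=0\}$ within distance $-\ell_i(y,-T)$. Along it $\cos z=e^b$ is convex, so $\int\sin z\,|dz|\leq2$. Hence $a_\ep(-T)\leq D^+(y,-T)+2$. Integrating in time, we obtain
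\[
a_\ep(t)\leq D^+(y,t)+2+\log\tfrac43+C_{T,t}(t+T)\ep^2\leq D^+(y,t)+3
\]
for small $\ep$. So some point with $\ph=1/2$ lies at distance $l\leq2(D^++3)$ from $p$. Extend a shortest geodesic from $p$ to this point. Since $\ph$ is concave and $\ph(p)\geq3/4$, it meets $\Gamma$ after total length at most $3l$.
\end{proof}

\noindent Estimate \eqref{inner} involves $x$, whereas \eqref{outer} involves $y$. To compare the two we need a scale invariant curvature estimate. Our solutions are collapsed, but they become non-collapsed when the circle is unwrapped.

In case (H) let $\hat D=D$. In case (G) fix $L\geq2$ and let $\hat D=\min\{D,-Lt-|y|\}$. For a constant $D_0$ put
\[
E_t=\{y : \hat D(y,t)\geq D_0\}.
\]
These sets are convex and shrink in time. We call every time \emph{admissible} in case (H), and the times $t\leq-D_0$ admissible in case (G).

\begin{lemm}\label{interior}
There are constants $D_0$ and $C_1$, depending only on $n$ and on $c$ or $L$, with the following property. The solution exists at all admissible times $t\geq-T$, and for $y\in E_t$
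\[
R(\iota y,t)\leq C_1\hat D(y,t)^{-2},\qquad\int_{-T}^tR(\iota y,s)\,ds\leq1 .
\]
Consequently, over $E_t$,
\begin{equation}\label{good}
|x(\iota y,t)-y|\leq1,\quad W(\iota y,t)\geq D(y,t)-3,\quad e^{-2}g(-T)\leq g(t)\leq g(-T).
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{Db}, $\cos z\leq e^{-D_0}$ over $E_{-T}$. For large $D_0$, the metric
\[
g(-T)=dy^2+\cot^2\!z\,db^2+\sin^2\!z\,d\theta^2
\]
is therefore within a factor $2$ of $dy^2+d\theta^2$ there.

Let $t$ be admissible, $y\in E_t$ and $r=\hat D(y,t)/2$. Then
\begin{equation}\label{fat}
|E_t\cap B(y,r/4)|\geq\kappa r^n,
\end{equation}
with $\kappa>0$ independent of $D_0$ and $T$. In case (H) this holds because $E_t\supset y+K_\Omega$ and $K_\Omega\supset B(-\omega_*,c)$. In case (G) it holds by convexity, because $B(0,|t|)\subset E_t\subset B(0,L|t|)$ and $r\leq L|t|/2$.

Let $J(t)=\sup_{y\in E_t}\int_{-T}^tR(\iota y,s)\,ds$, and suppose that $J(t)\leq1$. Then \eqref{good} follows from Lemma \ref{caloric}, from \eqref{inner} and from $0\leq\Ric\leq Rg$. In particular $d_s(\iota y,\Gamma)\geq2r-3>r$ for all $s\leq t$.

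Lift the flow to the cover $(N\setminus\Gamma)\times\R$ of $M_T\setminus\Gamma$. At each time $s\in[-T,t]$, the ball of radius $r$ around $(\iota y,0)$ is compact. It contains all points over $E_t\cap B(y,r/4)$ with $|\theta|\leq r/4$. By \eqref{good} and \eqref{fat}, its volume is at least $w(n,\kappa)r^{n+1}$. At time $-T$ we have $\cos z\leq e^{-r}$ on this ball, so $|\Riem|\leq r^{-2}$ there by \eqref{ricII}, if $D_0$ is large. Theorem \ref{local}(ii) now gives $R(\iota y,t)\leq C_1\hat D(y,t)^{-2}$, with $C_1$ independent of $D_0$.

Since $\hat D$ decreases at rate at least $2$, it follows that
\[
J\leq1\text{ on }[-T,t]\quad\Longrightarrow\quad J(t)\leq\frac{C_1}{2D_0}\leq\frac12,
\]
once $D_0\geq C_1$. The function $J$ starts at zero. It cannot jump upwards, because $E_t$ shrinks and the curvature is bounded on compact time intervals. So $J\leq1$ at all admissible times at which the solution exists.

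It remains to prove existence in case (G). At admissible times, $M_T$ has bounded diameter, and its volume is bounded below by \eqref{good}. By Bishop-Gromov, its unit balls are uniformly non-collapsed. Hence the curvature stays bounded (see \cite[Theorem 4.1]{SS} or Theorem \ref{local}(i)), and the solution continues.
\end{proof}

\noindent From now on $D$, $D^+$, $\hat D$ and $E_t$ are formed without the functions that were added in case (G).

\begin{theo}\label{limit}
There is a complete rotational ancient solution $(M,g(t))$ with $\curlR\geq0$, $\partial_tR\geq0$, $\ph<1$ and $W\leq d_t(\cdot,\Gamma)$. There is also a map $\iota:\R^n\to N$ which is $1$-Lipschitz at every time. For all admissible $t$ and all $y,y'\in E_t$, and for every $L\geq2$ in case (G), the following hold:
\begin{itemize}
\item[$(a_t)$] $d_t(\iota y,\iota y')\geq|y-y'|-2$.
\item[$(b_t)$] If $B(y,s)\subset E_t$, then the ball $B_t(\iota y,s/3)$ of $N$ lies in $\iota(B(y,s))$ and has volume at least $c_ns^n$.
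\item[$(c_t)$] $R(\iota y,t)\leq C_1\hat D(y,t)^{-2}$.
\item[$(d_t)$] $D(y,t)-3\leq W(\iota y,t)\leq d_t(\iota y,\Gamma)\leq6D^+(y,t)+18$.
\end{itemize}
In case (H) the solution is eternal and $R\leq45c^{-2}$.
\end{theo}

\begin{proof}
Let $o=\iota(0)\in M_T$ and $t_0=-D_0$, where $D_0$ belongs to $L=2$ in case (G). We may assume that $D_0$ is at least as large for all other $L$. By \eqref{good}, the volume of $B_t(o,1)\subset M_T$ is bounded below for $t\leq t_0$, uniformly in $T$. Theorem \ref{local}(i) then bounds $R(\cdot,t_0)$ on each ball $B_{t_0}(o,r)$, uniformly in $T$.

By Hamilton's Harnack inequality \cite{HaHa}, $(t+T)R(p,t)$ is non-decreasing in $t$. So these bounds extend to any compact interval of earlier times. The compactness theorem \cite{HaCo} gives a limit along a sequence $T\to\infty$. It is complete at time $t_0$, hence also at earlier times, and it satisfies $\partial_tR\geq0$. In case (H), Lemma \ref{caloric} gives convergence for all $t\in\R$.

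The $O(2)$-actions converge as well, since their orbits have length at most $2\pi$. The axis stays at bounded distance from $o$ by \eqref{outer}. So the limit is rotational.

On bounded subsets of $\R^n$ we have $\iota^*\bar g(t)\leq\iota^*\bar g(-T)$, and $\iota^*\bar g(-T)\to dy^2$. Thus the maps $\iota$ subconverge to a map which is $1$-Lipschitz at all times. On $M_T$, the estimates $(a_t)$--$(d_t)$ follow from Lemmas \ref{caloric}, \ref{barriers} and \ref{interior}. They pass to the limit, because the added functions tend to $-\infty$ locally uniformly.
\end{proof}

\section{Rescaling}

\noindent The following lemma uses only the conclusions of Theorem \ref{limit}.

\begin{lemm}\label{shape}
Consider sequences of either of the following kinds.
\begin{itemize}
\item[(1)] $t_j\to-\infty$, $r_j=2|t_j|$ and $y_j=0$. In this case let $Q=P_\Omega$.
\item[(2)] $t_j\in\R$ is arbitrary, $r_j\to\infty$ and $y_j=-(2t_j/c)\,\omega_*$, where we assume that $\la\cdot,\omega_*\ra\equiv c>0$ on $\Omega$. In this case let $Q=K_\Omega$.
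\end{itemize}
Then the maps $\xi\mapsto\iota(y_j+r_j\xi)$ are pointed Gromov-Hausdorff approximations from $(Q,0)$ to $(M,r_j^{-1}d_{t_j},\iota y_j)$, with errors tending to zero.
\end{lemm}

\begin{proof}
The orbits have bounded length, so we may replace $M$ by $N$. Put $k=1$ in case (1) and $k=0$ in case (2). Let $\delta(\xi)=k-\max_{\omega\in\Omega}\la\xi,\omega\ra$, so that $Q=\{\delta\geq0\}$. At the point $(y_j+r_j\xi,t_j)$ we have, for every $i$,
\[
r_j\delta(\xi)\leq D\leq D^+\leq r_j\big(k-\la\xi,\omega_i\ra\big)+4i .
\]
Since the $\omega_i$ are dense in $\Omega$,
\begin{equation}\label{depth}
r_j^{-1}D\to\delta\quad\text{and}\quad r_j^{-1}D^+\to\delta\qquad\text{locally uniformly in }\xi .
\end{equation}
We work on an arbitrarily large bounded range of $\xi$. In case (G) we choose $L$ so large that $\hat D=D$ on this range.

The function $\delta$ is concave, and it is positive at some point $\xi_0$. So the sets $r_j^{-1}(E_{t_j}-y_j)$ converge to $Q$ on our range. By $(a_t)$ and the Lipschitz bound for $\iota$, the distortion of our maps tends to zero.

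It remains to show that their images become dense. Let $p_0=\iota(y_j+r_j\xi_0)$. By $(d_t)$, $d_{t_j}(p_0,\Gamma)\geq r_j\delta(\xi_0)-3$. Let $p\in N\setminus\iota(E_{t_j})$ lie at distance $O(r_j)$ from $p_0$. A shortest geodesic from $p_0$ to $p$ first leaves the closed set $\iota(E_{t_j})$ at a point $p'=\iota y'$. We have $y'\in\partial E_{t_j}$ by $(b_t)$, and $|y'-y_j|=O(r_j)$ by $(a_t)$. So $D(y',t_j)=D_0$, and \eqref{depth} and $(d_t)$ give $d_{t_j}(p',\Gamma)=o(r_j)$. The distance to $\Gamma$ is concave and non-negative along the geodesic. Therefore
\[
d_{t_j}(p',p)\leq\frac{d_{t_j}(p',\Gamma)\,d_{t_j}(p_0,p')}{d_{t_j}(p_0,\Gamma)-d_{t_j}(p',\Gamma)}=o(r_j).\qedhere
\]
\end{proof}

\noindent We will also use Hamilton's distance estimate \cite[\S17]{HaFo}. If $R(\cdot,t_1)$ is bounded, then $R$ is bounded for all $t\leq t_1$, because $\partial_tR\geq0$. In that case
\begin{equation}\label{distort}
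d_s\leq d_t+C(t-s)\qquad\text{for }s\leq t\leq t_1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Take the solution of Theorem \ref{limit} and let $o=\iota(0)$. It comes out of $P_\Omega$ by Lemma \ref{shape}(1), and it satisfies (ii).

Suppose that $\Omega$ spans $\R^n$. Then $\curlR>0$ by Theorem \ref{positive}. If $P_\Omega$ is bounded, then $M$ is compact, and so it is diffeomorphic to $M_T\cong S^{n+1}$. If $P_\Omega$ is unbounded, then $M$ is non-compact by \eqref{distort}, and so it is diffeomorphic to $\R^{n+1}$ by the theorem of Gromoll and Meyer. This proves (i).

In the situation of (iii), $\Omega$ spans $\R^n$, so $P_\Omega$ contains no line. Suppose that $g(t_1)$ and $g(t_2)$ are isometric, with $t_1<t_2$. By backward uniqueness for complete solutions with bounded curvature \cite{Ko}, all the metrics $g(t_1-j(t_2-t_1))$, $j\geq 0$, are isometric. Hence $P_\Omega$ is the limit of spaces $(M,r_j^{-1}d_{t_1},p_j)$ with $r_j\to\infty$. After passing to a subsequence, there are two cases.

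Assume first that $s_j:=d_{t_1}(o,p_j)$ satisfies $s_j/r_j\to\infty$. The spaces $(M,s_j^{-1}d_{t_1},o)$ converge to a metric cone. So there are points $p_j'$ with $d_{t_1}(p_j,p_j')\sim s_j$ for which the comparison angle $\tilde\angle\,op_jp_j'$ tends to $\pi$. By monotonicity of comparison angles, the segments from $p_j$ to $o$ and to $p_j'$ converge to a line in $P_\Omega$. This is a contradiction.

Otherwise $s_j/r_j$ is bounded. Then $P_\Omega$ is isometric to the asymptotic cone of $g(t_1)$, so it is a convex cone with some apex $y_*$. For each $\omega\in\Omega$, the hyperplane $\{\la\cdot,\omega\ra=1\}$ supports $P_\Omega$ at the point $\omega$, and hence contains $y_*$. So $\Omega$ lies in the affine hyperplane $\{\la y_*,\cdot\ra=1\}$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{soliton}]
The constant $c=\la\cdot,\omega_*\ra|_\Omega$ is positive, so we are in case (H). Since $\omega_*$ is interior to the cone spanned by $\Omega$, the set $\Omega$ spans $\R^n$, and there is $\eta\in(0,1)$ with
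\[
\la\xi,\omega_*\ra\leq-\eta|\xi|\qquad\text{for all }\xi\in K_\Omega .
\]
Take the eternal solution of Theorem \ref{limit}. Put $y_t=-(2t/c)\,\omega_*$, fix a point $p\in M$, and let $r(t)=d_t(p,\iota y_t)$.

We first show that $p$ keeps returning to the moving tip $\iota y_t$. By Lemma \ref{shape}(2) there is $r_0$, independent of $t$, with the following property. If $r=r(t)\geq r_0$, then $d_t(p,\iota(y_t+r\xi))\leq\eta^2r/4$ for some unit vector $\xi\in K_\Omega$. At the time $t'=t+c\eta r/2$ we have $y_{t'}=y_t-\eta r\omega_*$. As distances do not increase,
\[
r(t')\leq r|\xi+\eta\omega_*|+\frac{\eta^2r}4\leq\Big(\sqrt{1-\eta^2}+\frac{\eta^2}4\Big)r\leq\Big(1-\frac{\eta^2}4\Big)r(t).
\]
Hence there are times $t_j\to\infty$ with $r(t_j)\leq r_0$.

The functions $\ell_i$ are invariant under $(y,t)\mapsto(y+y_{t_j},t+t_j)$. So the solutions $g(t+t_j)$, with the maps $\iota(\cdot+y_{t_j})$, satisfy the conclusions of Theorem \ref{limit} with the same constants. They are uniformly non-collapsed at $p$ by $(b_t)$ and $(d_t)$. A subsequence, pointed at $p$, converges to an eternal solution $(\tilde M,\tilde g(t),\tilde p)$ which again satisfies these conclusions. By Lemma \ref{shape}(2) its time slices have asymptotic cone $K_\Omega$, and by Theorem \ref{positive} it has $\curlR>0$. In particular $\tilde M\cong\R^{n+1}$.

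We now argue as Schulze and Simon do in \cite[Section 6]{SS}. The function $R(p,t)$ is bounded and non-decreasing, so on the limit $R(\tilde p,t)$ is constant in $t$. On $\tilde M$, the Harnack expression
\[
Z(Y)=\tfrac12\partial_tR+\la\nabla R,Y\ra+\Ric(Y,Y)
\]
is non-negative. It is minimised by $Y=-\frac12\Ric^{-1}\nabla R$. At $\tilde p$ we have $0\leq Z(Y)\leq Z(0)=0$ at all times. For the minimising field, the computation of Chow and Hamilton \cite{CH} and the matrix Harnack inequality give
\[
\Box Z(Y)\geq2R_{ij}(\nabla_kY_i-R_{ki})(\nabla_kY_j-R_{kj}).
\]
This is \cite[(10.73)]{CLN}, with the initial time sent to $-\infty$. By the strong maximum principle $Z(Y)\equiv0$, and so $\nabla Y=\Ric$. This tensor is symmetric and $\tilde M$ is simply connected. Therefore $Y=\nabla f$ and $\Ric=\nabla^2f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unbounded}]
Let $\Omega$ be arbitrary for the moment, and suppose that the solution of Theorem \ref{limit} has bounded curvature at one time. Let $\xi\in2P_\Omega$ and $r=2|t|$, with $t\to-\infty$. By Lemma \ref{shape}(1) at time $t$, there are points $\xi_t$ in a bounded subset of $P_\Omega$ with $d_t(\iota(r\xi),\iota(r\xi_t))=o(r)$. The same lemma at time $2t$, together with \eqref{distort}, gives
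\[
r|\xi-\xi_t|\leq d_{2t}(\iota(r\xi),\iota(r\xi_t))+o(r)\leq Cr+o(r),
\]
where $C$ does not depend on $\xi$. So $2P_\Omega$ lies within bounded distance of $P_\Omega$.

Now let $n=m-1\geq3$ and
\[
\Omega=\{(w,s)\in S^{n-1}\subset\R^{n-1}\times\R : |w-e_1/4|\leq1/4\}.
\]
This set spans $\R^n$. The set $P_\Omega$ is symmetric under $y_n\mapsto-y_n$, so its projection to $\R^{n-1}$ equals its intersection with $\R^{n-1}$. This is the solid paraboloid $\Pi=\{y_1+|y|\leq4\}$. As $2\Pi$ does not lie within bounded distance of $\Pi$, no time slice has bounded curvature. The remaining claims follow from Theorem \ref{main}(i).
\end{proof}

\appendix

\section{Positivity of the curvature operator}

\noindent We use Hamilton's strong maximum principle \cite[Section 8]{Ha86}, whose proof is local. For a solution with $\curlR\geq0$ on a connected manifold, the rank of $\curlR$ at any point is at least its rank at any point at an earlier time. On a time interval on which the rank is constant, the image of $\curlR$ is a parallel bundle of Lie subalgebras of $\Lambda^2TM$.

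\begin{theo}\label{positive}
If $\Omega$ spans $\R^n$, then every solution satisfying the conclusions of Theorem \ref{limit} has $\curlR>0$.
\end{theo}

\begin{proof}
The rank is constant for all sufficiently negative $t$, and it is enough to consider such times. If $A>0$ at $o=\iota(0)$, then the image of $\curlR$ contains $T_oN\wedge e_\theta$. This subspace generates $\mathfrak{so}(n+1)$, and we are done.

So suppose that $\ker A\neq0$ at $o$ along a sequence $t\to-\infty$. Both $\ker\curlR$ and $e_\theta$ are parallel along $N\setminus\Gamma$, and hence so is $\ker A$. Let $\gamma_t$ be a unit speed geodesic of $(N,\bar g(t))$ through $o$ tangent to $\ker A$. Then $\ph$ is affine along $\gamma_t$. It must be constant, since otherwise it would grow without bound in one direction. Thus $\gamma_t$ is defined on all of $\R$. With $r=2|t|$, we have
\[
d_t(\gamma_t,\Gamma)\geq W(o,t)\geq r-3 .
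\]

Fix $S>0$, and in case (G) take $L$ large compared with $S$. Suppose that $|s|\leq Sr$ and $\gamma_t(s)=\iota y$ with $y\in E_t$. Then $|y|\leq Sr+2$ by $(a_t)$. By $(d_t)$ and \eqref{depth}, $\hat D(y,t)\geq r/8$ when $|t|$ is large. In view of $(b_t)$, the segment $\gamma_t|_{[-Sr,Sr]}$ therefore never leaves $\iota(\{\hat D\geq r/8\})$.

By $(b_t)$ and $(c_t)$, the balls of radius $r/100$ centred on this segment have curvature $O(r^{-2})$ and volume at least a fixed multiple of $r^n$. So the injectivity radius of $N$ along the segment is at least a fixed multiple of $r$, by \cite{CGT}. By Lemma \ref{shape}(1), the rescaled geodesics subconverge to a locally minimising unit speed curve $\R\to P_\Omega$, which is a straight line. Its direction is orthogonal to $\Omega$, a contradiction.
\end{proof}

\section{A local curvature estimate by G.\,Perelman and B.-L.\,Chen}

\begin{theo}\label{local}
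Let $(M^m,g(t))_{t\in[0,t_1]}$ be a solution to Ricci flow with $\curlR\geq0$, not necessarily complete. Assume that for every $t$ the ball $B_t(p,r)$ is compact and has volume at least $wr^m$. There is $C=C(m,w)$ such that the following hold.
\begin{itemize}
\item[(i)] $|\Riem|\leq C(r^{-2}+t^{-1})$ on $B_t(p,r/4)$ for all $t\in(0,t_1]$.
\item[(ii)] If in addition $|\Riem|\leq r^{-2}$ on $B_0(p,r)$ at time $0$, then $|\Riem|(p,t)\leq Cr^{-2}$ for all $t\in[0,t_1]$.
\end{itemize}
\end{theo}

\noindent Part (i) is \cite[Corollary 11.6(a)]{Pe}, applied on time intervals of length at most $r^2$; see also \cite[Corollary 45.1]{KL}. It implies (ii) for $t\geq r^2$. For $t\leq r^2$ it gives $|\Riem|\leq K/t$ on $B_t(p,r/4)$, for some $K=K(m,w)\geq1$. By \cite[Theorem 3.1]{Chen}, this bound and the initial bound together imply $|\Riem|(p,t)\leq e^{C(m)K}(r/4)^{-2}$.

\begin{thebibliography}{99}

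\bibitem{BKN} I.~Bakas, S.~Kong and L.~Ni, \emph{Ancient solutions of Ricci flow on spheres and generalized Hopf fibrations}, J. Reine Angew. Math. \textbf{663} (2012).

\bibitem{BL} R.~Bamler and Y.~Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, {\tt arXiv:2611.29246}.

\bibitem{BBLL} T.~Bourni, T.~Buttsworth, R.~Lafuente and M.~Langford, \emph{Ancient Ricci flows of bounded girth}, preprint (2023).

\bibitem{BLT} T.~Bourni, M.~Langford and G.~Tinaglia, \emph{Ancient mean curvature flows out of polytopes}, Geom. Topol. \textbf{26} (2022).

\bibitem{Br} S.~Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020).

\bibitem{BDS} S.~Brendle, P.~Daskalopoulos and N.~\v{S}e\v{s}um, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. \textbf{226} (2021).

\bibitem{CLL} P.-Y.~Chan, Y.~Lai and M.-C.~Lee, \emph{Higher-dimensional flying wing steady Ricci solitons}, {\tt arXiv:2510.23005}.

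\bibitem{CG} J.~Cheeger and D.~Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972).

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem{Chen} B.-L.~Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

\bibitem{CZ} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006).

\bibitem{CH} B.~Chow and R.S.~Hamilton, \emph{Constrained and linear Harnack inequalities for parabolic equations}, Invent. Math. \textbf{129} (1997).

\bibitem{CLN} B.~Chow, P.~Lu and L.~Ni, \emph{Hamilton's Ricci flow}, Graduate Studies in Mathematics 77, Amer. Math. Soc., 2006.

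\bibitem{Chu} S.-C.~Chu, \emph{Type II ancient solutions to the Ricci flow on surfaces}, Comm. Anal. Geom. \textbf{15} (2007).

\bibitem{DS} P.~Daskalopoulos and N.~\v{S}e\v{s}um, \emph{Eternal solutions to the Ricci flow on $\R^2$}, Int. Math. Res. Not. (2006).

\bibitem{Deng} Y.~Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, {\tt arXiv:2611.39905}.

\bibitem{Fang} H.~Fang, \emph{Symmetry and uniqueness of four-dimensional steady Ricci solitons}, {\tt arXiv:2612.01639}.

\bibitem{Fa} V.A.~Fateev, \emph{The sigma model (dual) representation for a two-parameter family of integrable quantum field theories}, Nuclear Phys. B \textbf{473} (1996).

\bibitem{HN} F.~Hamel and N.~Nadirashvili, \emph{Travelling fronts and entire solutions of the Fisher-KPP equation in $\R^N$}, Arch. Ration. Mech. Anal. \textbf{157} (2001).

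\bibitem{Ha86} R.S.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986).

\bibitem{HaHa} R.S.~Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. \textbf{37} (1993).

\bibitem{HaEt} R.S.~Hamilton, \emph{Eternal solutions to the Ricci flow}, J. Differential Geom. \textbf{38} (1993).

\bibitem{HaCo} R.S.~Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. \textbf{117} (1995).

\bibitem{HaFo} R.S.~Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, Int. Press, 1995.

\bibitem{HaNS} R.S.~Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. \textbf{7} (1999).

\bibitem{KL} B.~Kleiner and J.~Lott, \emph{Notes on Perelman's papers}, Geom. Topol. \textbf{12} (2008).

\bibitem{Ko} B.~Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).

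\bibitem{Lai1} Y.~Lai, \emph{A family of 3d steady gradient solitons that are flying wings}, J. Differential Geom. \textbf{126} (2024).

\bibitem{Lai2} Y.~Lai, \emph{3D flying wings for any asymptotic cones}, {\tt arXiv:2207.02714}.

\bibitem{Mo} L.~Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985).

\bibitem{Pe} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, {\tt arXiv:math/0211159}.

\bibitem{SS} F.~Schulze and M.~Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. \textbf{275} (2013).

\bibitem{Shi} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

\end{thebibliography}
\end{document}
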